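\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\ch}{\mathfrak c}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist{itemsep=2pt,topsep=4pt}
\title{Optimal Degree from Thin Structure:\\
Sum-of-Squares Lower Bounds for Planted Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
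\maketitle

\begin{abstract}
Sum-of-squares (SoS) proofs of degree $d$ improve the $\sqrt n$ spectral
bound on the clique number of $G(n,1/2)$ by a factor $2^{\Omega(d)}$.
The lower bound of Barak, Hopkins, Kelner, Kothari, Moitra, and Potechin
leaves room for a far larger improvement, $2^{O(\sqrt{d\log n})}$.
We show that the exponential rate is the true one. For every $q\le1/2$,
with high probability, $G(n,q)$ admits degree-$d$ pseudoexpectations
satisfying all clique constraints, including the exact size constraint,
whenever
\[
 d\le k\le\sqrt n\,\bigl(q^d/\log n\bigr)^K .
\]
Here $K$ is absolute and $d$ may grow with $n$. Hence the degree needed to
refute a clique of size $n^{1/2-\eps}$ in $G(n,1/2)$ is $\Theta(\eps\log n)$.
The earlier bounds were $\Omega(\eps^2\log n)$ without the exact size
constraint and $\Omega(\eps^2\log n/\log\log n)$ with it.

The proof restricts pseudo-calibration to shapes of treewidth $O(d)$, by
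excluding vertex sets that no minimum separator can cut. A pruning lemma
shows that any other relevant separator damages such a set only locally.
Every intersection term is then dominated by the main term of another
construction of the same kind, and a separation argument produces a
positive mixture.
\end{abstract}

\section{Introduction}

The largest clique of $G(n,1/2)$ has about $2\log n$ vertices, but no
polynomial-time method is known to certify a bound of smaller order than
$\sqrt n$. More time buys a better bound. Fixing $t$ vertices of a
hypothetical clique confines the others to about $n/2^t$ common neighbors,
where the spectral bound is of order $\sqrt{n/2^t}$ \cite{AKS}.
Feige and Krauthgamer proved that the Lov\'asz--Schrijver hierarchy achieves
this rate and no better \cite{FK}. The sum-of-squares (SoS) hierarchy is much
stronger, and its failure is a principal piece of evidence for the planted
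clique conjecture. \emph{Can SoS convert degree into a clique bound at a
better than exponential rate?} We prove that it cannot, up to one fixed
power of $\log n$.

To see the difficulty, encode the edges by signs $\xi_e$. Pseudo-calibration
\cite{BHKKMP} proposes the moments
\begin{equation}\label{eq:pc}
 y(R)=\sum_{H:\ |R\cup V(H)|\le m}(k/n)^{|R\cup V(H)|}\prod_{e\in H}\xi_e .
\end{equation}
When $k=n^{1/2-\eps}$, each additional vertex of $H$ reduces the norm of the
corresponding graph matrix by about $n^{-\eps}$. Positivity at degree $d$
requires accuracy $n^{-\Theta(d)}$, so $m$ must be of order $d/\eps$.
There are $2^{\binom v2}$ graphs on $v$ vertices, however, and the terms
of the series begin to grow once $v$ is of order $\eps\log n$. The two
requirements are compatible only for $d=O(\eps^2\log n)$. Better norm
estimates for individual shapes do not remove this obstruction, because it
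comes from the number of shapes.

The first SoS lower bounds for the problem are due to Meka, Potechin, and
Wigderson \cite{MPW}, and degree four was settled up to logarithms in
\cite{HKPRS}. Barak et al.\ \cite{BHKKMP} reached
$k=n^{1/2-O(\sqrt{d/\log n})}$, with the size constraint imposed in
expectation. Pang \cite{Pang} imposed it exactly, at degree
$\Omega(\eps^2\log n/\log\log n)$. Recent progress concerns the lowest
degrees. Potechin and Xu \cite{PX} found the leading constant at degree two.
Xu, Fu, Qiao, and Tao \cite{XFQT} determined the norm scale of every fixed
graph matrix and proved full feasibility at degree four for $k\le c\sqrt n$.
They ask whether such estimates can be made uniform enough for growing
degree, which was the starting point of this work. For general $d$, the
bound of \cite{BHKKMP} is recorded as the best known in \cite{KM}.

\subsection{The optimal degree tradeoff}

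\begin{definition}[Clique feasibility]
Let $d\ge2$ be even and $k$ real. The pair $(G,k)$ is \emph{feasible at degree
$d$} if some linear functional $\cL$ on polynomials of degree at most $d$
has $\cL(1)=1$, is nonnegative on squares, and vanishes on all multiples of
\[
 x_i^2-x_i,\qquad x_ix_j\ \ (\{i,j\}\text{ a nonedge}),\qquad
 \textstyle\sum_ix_i-k
\]
of degree at most $d$. Let $d(G,k)$ be the least degree at which $(G,k)$
is infeasible.
\end{definition}

\begin{theorem}[Feasibility at every degree]\label{thm:main}
There are absolute constants $K,n_0$ with the following property. Let
$n\ge n_0$, $0<q\le1/2$, and $G\sim G(n,q)$. With probability at least
$1-n^{-10}$, the pair $(G,k)$ is feasible at degree $d$ for all even
$d\ge2$ and all real $k$ with
\[
 d\le k\le\sqrt n\,\bigl(q^d/\log n\bigr)^K .
\]
\end{theorem}

The power of $\log n$ does not depend on $d$, and no relation between $d$,
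$q$, and $n$ is assumed. The exact size constraint is the more demanding
formulation, so the bound also holds for the value of the usual Lasserre
relaxation. The converse is the standard conditioning argument
\cite{AKS,FK}.

\begin{proposition}[Upper bound]\label{prop:upper}
With probability at least $1-n^{-10}$, for every integer $0\le t\le\log n$,
feasibility at degree $2t+2$ implies $k=O(\sqrt{nq^t}+\log n)$.
\end{proposition}

Solving the two inequalities for the degree gives its order of magnitude.

\begin{corollary}[The SoS degree of clique]\label{cor:degree}
With probability at least $1-2n^{-10}$, for all
$\log^2n\le k\le\sqrt n/(\log n)^{2K}$,
\[
 d(G,k)=\Theta\!\left(1+\frac{\log(\sqrt n/k)}{\log(1/q)}\right),
\]
with absolute implied constants. For $q=1/2$ and $k=n^{1/2-\eps}$ in this
range, $d(G,k)=\Theta(\eps\log n)$.
\end{corollary}

For example, at $q=1/2$ and $k=\sqrt n/2^{\sqrt{\log n}}$ the earlier bounds
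exclude only a constant degree, whereas the true degree is
$\Theta(\sqrt{\log n})$. The theorem does not recover the log-free result
of \cite{XFQT} at $d=4$. At density $1/2$ its logarithmic factor is absorbed
into $2^{O(d)}$ once $d\ge\log\log n$.

\subsection{Application: average-case $k$-clique}

Uniformity in $q$ also covers small cliques in sparse graphs. For
$3\le k\le\log n$ and $q=n^{-2/(k-2)}$, the expected number of $k$-cliques in
$G(n,q)$ is at most $1/n$. Theorem~\ref{thm:main} nevertheless gives
feasibility for all $d\le(k-2)/(8K)$. Thus SoS needs degree $\Theta(k)$ to
refute $k$-clique on these graphs, the same order as exhaustive search.

\subsection{Proof ideas: thin shapes, pruning, and mixtures}

\paragraph{Keeping only thin shapes.}
We retain in \eqref{eq:pc} only graphs of treewidth $O(d)$. Up to logarithmic
factors there are $2^{O(d)}$ choices per vertex, so the obstruction above
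disappears. Treewidth is a natural parameter here. It governs the Lasserre
hierarchy for graph isomorphism \cite{RS}, and counts of bounded-treewidth
graphs detect planted cliques \cite{KM}. A structural truncation of
pseudo-calibration, by connectivity, was used in \cite{JPRTX}.
Our restriction must respect the factorization of a shape along minimum
separators. We therefore express it by forbidding certain vertex sets,
called knots, which those separators never meet.

\paragraph{Localizing the damage at other separators.}
Intersection terms in the recursion of \cite{BHKKMP} require cuts that exceed
the minimum by some $j\ge1$. They gain a factor $n^{-j/4}$, but they can pass
through knots. The coefficients then fail to factor, and the resulting
vectors need not be controlled by the main term. Knots are defined with a
small volume penalty, so a cut knot can be repaired by removing few vertices.
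This step is analogous to expander pruning \cite{SW}. The removed part can
be described by vertex types at cost $n^{cj}$, with $c$ as small as we wish.

\paragraph{Mixing the constructions.}
This description turns each error vector into a combination of main vectors
of other constructions. We work with a family closed under the operation.
Against any proposed refutation, a member with nearly the largest weighted
main term dominates its own errors. Convex separation then supplies one
mixture that defeats all refutations.

\subsection{Dependencies and reading guide}

Section~\ref{sec:models} fixes the parameters and the single random event
used for Theorem~\ref{thm:main}. Section~\ref{sec:knots} develops knots.
Section~\ref{sec:systems} defines the family of moments and states the
transfer theorem, which is proved in Appendix~\ref{app:transfer}.
Sections~\ref{sec:positive} and~\ref{sec:size} establish positivity and the
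size constraint. Appendix~\ref{app:upper} proves
Proposition~\ref{prop:upper}. Apart from textbook facts, the only external
input is the Seymour--Thomas theorem, stated in Section~\ref{sec:knots}.

\section{Models and reductions}\label{sec:models}

Logarithms are to base two. Put $b=1/q$ and $\xi_e=b\one\{e\in G\}-1$. These
variables are independent and centered, $|\xi_e|\le b$, and $1+\xi_e$
vanishes on nonedges. For a graph $H$ with vertices in $[n]$, let
$\xi_H=\prod_{e\in H}\xi_e$.

Three absolute constants are chosen in order: $K_1$ large, $\delta$ small,
and $K_2$ large. Constants in $O(\cdot)$ depend on none of them, and $n$ is
sufficiently large. Fix an integer $r$ with
\begin{equation}\label{eq:r}
 \log n\le b^r\le n^{\min\{\delta,\,1/(10K_2)\}},
\end{equation}
and set
\[
 m=\lfloor\delta\log_bn\rfloor,\qquad p=\frac{b^{-K_2r}}{\sqrt n},\qquad
 \eta=\frac r{3m},\qquad \theta=b^{-3K_1m}.
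\]
Then $r\le m$, $3m\le\log n\le b^r$, and $p\ge n^{-3/5}$.

For a vertex set $C$, write $N(C)$ for its neighbors outside $C$, and put
$N[C]=C\cup N(C)$ and $\partial C=|N(C)|$. Since $|N[C]|$ is a coverage
function, $\partial$ is submodular.

Call a graph \emph{thin} if its treewidth is less than $144r$. A thin graph
on $v\le3m$ vertices has $O(rv)$ edges, and there are $b^{O(rv)}$ thin graphs
on a given set of $v$ vertices. Indeed, the vertices can be ordered so that
the bag of each new vertex arises from an earlier bag by adding that vertex
and dropping at most one other. Each step has at most $v^32^{144r}$ outcomes,
including the choice of neighbors in the bag.

\subsection{Ribbons and leftmost cuts}

The notions in this subsection come from \cite{BHKKMP}. A \emph{ribbon}
$\rho$ is a graph on a vertex set $W_\rho$, with boundaries $U_\rho,V_\rho$
of size at most $r$, such that no vertex of
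$\rho^\circ=W_\rho\setminus(U_\rho\cup V_\rho)$ is isolated. Its transpose
$\rho^*$ exchanges the boundaries. The composite $\sigma\gamma$ is formed
from disjoint copies by identifying $V_\sigma$ with $U_\gamma$.
A set $X$ is \emph{linked} to $S$ if there are $|X|$ disjoint paths from
$X$ to $S$; paths of length zero are allowed. For $A\subseteq W_\rho$ put
\[
 X(A)=(N[A]\cup U_\rho)\setminus A .
\]
The function $|X(A)|$ is submodular. Its minimum over sets $A$ disjoint from
$S$ is the minimum size of a separator between $U_\rho$ and $S$.

\begin{definition}[Left and middle ribbons]
Put $A_\sigma=W_\sigma\setminus V_\sigma$. The ribbon $\sigma$ is \emph{left}
if $V_\sigma$ spans no edge, $X(A_\sigma)=V_\sigma$, and
$|X(A)|>|V_\sigma|$ for all $A\subsetneq A_\sigma$. It is \emph{trivial} if
also $A_\sigma=\varnothing$. A ribbon $\tau$ is \emph{middle} if
$|U_\tau|=|V_\tau|$ and $U_\tau$ is linked to $V_\tau$.
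\end{definition}

In a left ribbon, $V_\sigma$ is linked to $U_\sigma$ by Menger's theorem,
and $|U_\sigma|>|V_\sigma|$ unless $\sigma$ is trivial.

\begin{lemma}[Leftmost cut]\label{lem:cut}
Let $V_\rho\subseteq S\subseteq W_\rho$. There is a unique factorization
$\rho=\sigma\gamma$ such that $\sigma$ is left, $S\subseteq W_\gamma$, and
$U_\gamma$ is linked to $S$ in $\gamma$. For any left $\sigma$, a composite
$\sigma\gamma$ is left if and only if $\gamma$ is left.
\end{lemma}
\begin{proof}
If $\sigma$ is left, submodularity gives $|X(A\cup A_\sigma)|\le|X(A)|$ in
$\sigma\gamma$, strictly unless $A\supseteq A_\sigma$. For
$A'\subseteq W_\gamma$, the set $X(A_\sigma\cup A')$ in $\sigma\gamma$ equals
$X(A')$ in $\gamma$. These facts give the second assertion. With Menger's
theorem, they also show that the conditions in the first assertion hold
exactly when $A_\sigma$ is the smallest minimizer of $|X(A)|$ among sets
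disjoint from $S$, and $\sigma$ consists of $A_\sigma\cup X(A_\sigma)$ with
the edges meeting $A_\sigma$. A submodular function has a unique smallest
minimizer.
\end{proof}

Applying the lemma from both ends writes every ribbon uniquely as
$\sigma\tau\sigma'^*$, with $\sigma,\sigma'$ left and $\tau$ middle.
Every such triple occurs.

\subsection{One event for all shapes}

The following count yields both the norm bound and the intersection
estimate.

\begin{lemma}[First and last occurrences]\label{lem:sweep}
Let $\rho_1,\dots,\rho_l$ be ribbons with vertex sets $W_i\subseteq[n]$ and
$V_{\rho_i}=U_{\rho_{i+1}}$. Put $W=\bigcup W_i$, and let
$U_{\rho_1}\subseteq W_0\subseteq W$ and
$V_{\rho_l}\subseteq W_{l+1}\subseteq W$. Suppose each edge of each $\rho_i$
is contained in some $W_{i'}$ with $i'\ne i$. If $\rho_i$ has $z_i$ disjoint
paths from $\bigcup_{i'<i}W_{i'}$ to $\bigcup_{i'>i}W_{i'}$, then
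\[
 |W\setminus W_0|+|W\setminus W_{l+1}|\le\sum_{i=1}^l(|W_i|-z_i).
\]
\end{lemma}
\begin{proof}
Call a vertex of $\rho_i$ early if it lies in the first union, and late if it
lies in the second. Each edge has two early ends or two late ends. Hence
every vertex is early or late, and each of the $z_i$ paths contains a vertex
that is both. Thus at most $|W_i|-z_i$ first and last occurrences take place
in $W_i$. The left side counts these occurrences over $1\le i\le l$.
\end{proof}

A \emph{shape} $\alpha$ is a graph with two ordered boundaries. Its graph
matrix $M_\alpha$ is indexed by the labels of the boundaries. Each entry sums
$\xi_{\varphi(\alpha)}$ over the injections $\varphi$ into $[n]$ that extend
those labels. We need a crude form of the bound in \cite{AMP}.

\begin{lemma}[Uniform norm bound]\label{lem:norm}
With probability at least $1-n^{-10}$, every shape with $v\le\log n$ vertices
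satisfies
\[
 \norm{M_\alpha}\le b^{e}(\log n)^{5f}n^{(v+h-s)/2}.
\]
Here $e$ counts edges, $f$ counts vertices not common to both boundaries,
$h$ counts isolated vertices on neither boundary, and $s$ is the minimum size
of a separator between the boundaries.
\end{lemma}
\begin{proof}
The $h$ isolated vertices contribute at most $n^h$, and the case $f=0$ is
immediate. Assume $h=0<f$ and put $L=\lceil\log^3n\rceil$. A term of
$\tr(M_\alpha M_\alpha^*)^L$ has mean zero unless each of its edges occurs
in two of the $2L$ copies. In that case apply Lemma~\ref{lem:sweep}, whose
proof uses no bound on boundary sizes, with $W_0=W_{2L+1}$ the initial
boundary. The term has at most $v+L(v-s)$ distinct labels. There are at most
$(2Lf)^{2Lf}$ equality patterns, so
\[
 \mathbb E\tr(M_\alpha M_\alpha^*)^L
 \le n^v\bigl(b^e(2Lf)^fn^{(v-s)/2}\bigr)^{2L}.
\]
By Markov's inequality the claim fails with probability at most $n^v4^{-L}$.
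There are $2^{O(\log^2n)}$ shapes.
\end{proof}

This event does not depend on $r$. We fix a graph $G$ in it; the rest of the
proof of Theorem~\ref{thm:main} is deterministic.

\section{Knots and their pruning}\label{sec:knots}

Throughout this section $H$ has at most $3m$ vertices. Put
\[
 g_0=14r,\qquad g=24r,\qquad \Phi(C)=\partial C+\eta|C| .
\]
The function $\Phi$ is submodular, and $\eta|C|\le r$. Let $H_C$ be the graph
on $N[C]$ formed by the edges that meet $C$. A function of $C$ is
\emph{local} if it depends only on the isomorphism class of $(H_C,C)$.
In particular, it ignores edges inside $N(C)$. Two sets \emph{touch} if they
intersect or are adjacent.

A \emph{haven} in a graph $F$ assigns to each set $Z$ of at most $6g$ vertices
a component $\beta(Z)$ of $F-Z$, so that $\beta(Z')\subseteq\beta(Z)$ whenever
$Z\subseteq Z'$. Seymour and Thomas \cite{ST} proved that every graph of
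treewidth at least $w$ has such an assignment on the sets of size at most
$w$. Thus every graph that is not thin has a haven.

\begin{definition}[Blocks and heavy sets]
A \emph{block} of $H$ is a set $I$ with $\partial I\le g$, together with a
graph $F$ satisfying $F_I=H_I$ and a haven $\beta$ of $F$ with
$\beta(N(I))\subseteq I$. For a set $Z$ of at most $4g$ vertices of $H$, put
\[
 I[Z]=\beta\bigl(N(I)\cup(Z\cap I)\bigr).
\]
A set $D$ is \emph{heavy} for this block if $\partial D\le4g$ and
$I[N(D)]\subseteq D$.
\end{definition}

The auxiliary graph $F$ lets a block keep its haven when the part of $H$
outside it is replaced. The set $I[Z]$ is a nonempty connected subset of
$I\setminus Z$, and it decreases as $Z$ grows. Hence, if $N(D)\subseteq Z$
and $|Z|\le4g$,
\begin{equation}\label{eq:heavy}
 I[Z]\subseteq D\ \text{ if $D$ is heavy},\qquad
 I[Z]\cap N[D]=\varnothing\ \text{ otherwise}.
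\end{equation}
In particular, among sets with $\partial\le2g$, intersections and supersets
of heavy sets are heavy.

A heavy set $I'\subseteq I$ with $\partial I'\le g$ is again a block, with the
same $F$ and $\beta$. Indeed, $\beta(N(I'))$ contains $I[N(I')]$, so it meets
$I'$ and lies in it. The two blocks have the same heavy sets, because
$I[Z]$ and $I'[Z]$ both contain $\beta(N(I)\cup N(I')\cup(Z\cap I))$.

\begin{definition}[Knots and slack]
A set $C$ is a \emph{knot} for a block $I\subseteq C$ if
$\partial D>\partial C$ for every heavy $D\subsetneq C$. Its \emph{slack} is
the maximum of $\Phi(C)-\Phi(D)$ over heavy $D\subseteq C$.
For an integer $0\le\ell\le10r$, let $\slk_\ell(C)$ be the least slack over
all such blocks with $\partial I\le g_0+\ell$, and let it be $\infty$ if
there is none. A knot is \emph{$\ell$-basic} if it is its own block, has
slack zero, and has $\Phi(C)\le g_0-\ell$.
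\end{definition}

These notions are local. A knot satisfies $\partial C\le\partial I\le g$ and
is heavy. It is connected, since its component containing $I[N(C)]$ is heavy
and has no larger boundary. A block that minimizes $\Phi$ among its heavy
subsets is a knot of slack zero, because $\eta>0$.

\begin{lemma}[Existence]\label{lem:exist}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $H$ is not thin and $|R|\le3r$, then some knot disjoint from $R$ is
$\ell$-basic for all $\ell\le10r$.
\item If $C$ is an $(\ell+1)$-basic knot and $x$ is any vertex, then
$C\setminus\{x\}$ contains an $\ell$-basic knot.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take a haven $\beta$ of $H$. Among the sets $D$ disjoint from $R$ with
$\partial D\le6g$ and $\beta(N(D))\subseteq D$, choose $C$ minimizing $\Phi$.
The complement of $R$ qualifies, so $\Phi(C)\le4r=g_0-10r$. Thus $C$ is a block
with $F=H$. Its heavy subsets also qualify, so its slack is zero.

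(b) By \eqref{eq:heavy}, $C\setminus\{x\}$ is heavy, and
$\Phi(C\setminus\{x\})\le\Phi(C)+1$. Among its heavy subsets choose one
minimizing $\Phi$.
\end{proof}

\begin{lemma}[Union]\label{lem:union}
If $C_1$ and $C_2$ touch, then
$\slk_\ell(C_1\cup C_2)\le\slk_\ell(C_1)+\slk_\ell(C_2)$.
\end{lemma}
\begin{proof}
Assume both slacks are finite, and let the blocks $I_1,I_2$ attain them.
Put $D_1=C_1\setminus N[C_2]$ and $D_2=C_2\setminus N[C_1]$. These are proper
subsets of $C_1$ and $C_2$. The inclusion
\[
 N(D_1)\subseteq(N(C_1)\setminus C_2)\cup(C_1\cap N(C_2))
\]
and its counterpart give
$\partial D_1+\partial D_2\le\partial C_1+\partial C_2$. So some $D_i$ is not
heavy for $I_i$; say $i=1$. By \eqref{eq:heavy} with
$Z=N(C_1)\cup N(C_2)$, the set $C_2$ is then heavy for $I_1$.

If $D$ is heavy for $I_i$ and $\partial D\le2g$, then $D\cap C_i$ is heavy.
Submodularity gives
\[
 \partial(D\cup C_i)\le\partial D,\qquad
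 \Phi(D\cup C_i)\le\Phi(D)+\slk_\ell(C_i),
\]
and the first inequality is strict unless $C_i\subseteq D$.
Let $C=C_1\cup C_2$, and let $D\subseteq C$ be heavy for $I_2$ with
$\partial D\le2g$. Adjoin first $C_2$ and then $C_1$. We obtain
$\partial C\le\partial D$, strictly unless $D=C$, and
$\Phi(C)\le\Phi(D)+\slk_\ell(C_1)+\slk_\ell(C_2)$. The case $D=C_2$ shows
$\partial C\le g$, so both conclusions also hold when $\partial D>2g$.
Thus $C$ is a knot for $I_2$ with the required slack.
\end{proof}

A \emph{separation} is a partition $(A,X,B)$ of the vertices with no edge
between $A$ and $B$.

\begin{lemma}[Pruning]\label{lem:prune}
Let $(A,X,B)$ be a separation with $|X|\le r$, and let $R$ be a vertex set.
Suppose $X$ is linked to $R$ within $A\cup X$, and there are $|X|-j$ disjoint
paths from $X$ to $R$ within $X\cup B$. Let $\ell+j\le10r$. Let
$C_1,\dots,C_c$ be pairwise nontouching sets of finite $\slk_\ell$ that meet
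$X$ and avoid $R$. Put
\[
 j_i=|X\cap C_i|-|B\cap N(C_i)| .
\]
Then $j_i\ge1$ and $\sum_ij_i\le j$. Moreover, for each $i$ there is a set
$C_i'\subseteq C_i\cap A$ with
\begin{equation}\label{eq:core}
 \partial C_i'\ge\partial C_i,\qquad
 \slk_{\ell+j}(C_i')+\eta|C_i\setminus C_i'|\le\slk_\ell(C_i)+j_i .
\end{equation}
In particular, if $j=0$, no knot disjoint from $R$ meets $X$.
\end{lemma}
\begin{proof}
Shorten all the paths so that they meet $X$ only at their first vertex.
Write $C=C_i$, and let the block $I$ attain $\slk_\ell(C)$. A path within
$A\cup X$ that starts in $C$ leaves $C$ through $A\cap N(C)$. Therefore
\[
 \partial(C\cap B)\le\partial C+|X\cap C|-|A\cap N(C)|\le\partial C ,
\]
and $C\cap B$ is not heavy. The connected set $I[N(C)\cup X]$ must then lie
in $C\cap A$, which is heavy. Thus
$\partial C<\partial(C\cap A)\le\partial C+j_i$, and $j_i\ge1$.

Put $D=\bigcup_iC_i$. At least $|X\cap D|-j$ of the paths within $X\cup B$
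start in $D$, and each contains a vertex of $B\cap N(D)$. Hence
$\sum_ij_i\le|X\cap D|-|B\cap N(D)|\le j$.

Among the heavy subsets of $C\cap A$ with least boundary, choose $C'$
inclusion-minimal. Then $\partial C\le\partial C'\le\partial C+j_i$. Since
$I\cup C'$ is a heavy subset of $C$,
\[
 \partial(I\cap C')\le\partial I+\partial C'-\partial(I\cup C')
 \le\partial I+j_i\le g_0+\ell+j .
\]
So $I\cap C'$ is a block with the same heavy sets as $I$, and $C'$ is a knot
for it. Finally, $\Phi(C')\le\Phi(C)+j_i-\eta|C\setminus C'|$, while every
heavy subset of $C'$ has $\Phi\ge\Phi(C)-\slk_\ell(C)$.
\end{proof}

Inequality \eqref{eq:core} is an amortized bound. Every removed vertex is
paid for, at rate $\eta$, by the excess of the cut or by a loss of slack.

\section{Weight systems and the transfer theorem}\label{sec:systems}

We now give the vertices types. Local functions may depend on the types
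in $N[C]$. We use the convention $\theta^\infty=0$.

\begin{definition}[Weight system]\label{def:system}
A \emph{system} $\omega$ of level $\ell\le10r$ consists of:
\begin{enumerate}[label=(\roman*)]
\item a finite set $\cT$ of types, a subset $\cT_0$ of \emph{root types},
and weights $\mu\ge0$ on $\cT$ with $1\le\mu(\cT_0)\le\mu(\cT)\le2$;
\item symmetric edge weights $\Gamma:\cT^2\to[0,1]$, equal to $1$ on $\cT_0^2$;
\item a local family of \emph{forbidden} sets, all with $\slk_0=0$, which
contains every $\ell$-basic knot whatever its types;
\item a real local function $\zeta$ of connected sets with
$|\zeta(C)|\le2^{-3m}\theta^{\slk_\ell(C)}$.
\end{enumerate}
\end{definition}

A system of level $\ell$ also has every higher level. Extend $\zeta$ to all
sets by multiplying over components. For a vertex set $S$ in a typed graph,
let $\kappa(S)$ be the indicator that $S$ contains no forbidden set, and put
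\[
 Z(S)=\sum_{D\subseteq S}\zeta(D),\qquad \phi(S)=\kappa(S)Z(S).
\]
Then $|Z|\le2$, and $\phi$ is multiplicative over nontouching sets.
For a typing $t$ write $\mu(t)=\prod_x\mu(t_x)$ and
$\Gamma_t(H)=\prod_{xy\in H}\Gamma(t_x,t_y)$. For a graph $H$ on
$W\supseteq R$, with $|R|\le2r+1$, define
\begin{equation}\label{eq:moments}
 w_\omega(H,R)=\sum_{t:\ t(R)\subseteq\cT_0}
        \mu(t)\,\Gamma_t(H)\,\phi(W\setminus R),\qquad
 y_\omega(R)=\sum_Hp^{|W|}w_\omega(H,R)\,\xi_H .
\end{equation}
The second sum is over graphs with $R\subseteq W\subseteq[n]$ and $|W|\le m$
that have no isolated vertex outside $R$. By Lemma~\ref{lem:exist}(a), only
thin graphs contribute, and $|w_\omega|\le2^{|W|+1}$. Since $w_\omega$
ignores edges inside $R$, the moment $y_\omega(R)$ vanishes unless $R$ is a
clique of $G$. Let $M_\omega$ be the matrix $(y_\omega(U\cup V))$, indexed by
the cliques of size at most $r$.

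\subsection{Left functions and energy}

Let $\gamma$ be a left ribbon with $U_\gamma$ ordered, and let $t$ be a typing
of $\gamma$. For a left ribbon $\sigma$ in $[n]$ with $|V_\sigma|=|U_\gamma|$,
identify $V_\sigma$ with $U_\gamma$ in increasing order and put
\begin{equation}\label{eq:F}
 F_{\gamma,t}(\sigma)=\sum_{t|_{A_\sigma}}\mu(t|_{A_\sigma})\,
 \one\{t(U_\sigma)\subseteq\cT_0\}\,\Gamma_t(\sigma\gamma)\,
 \phi\bigl((\sigma\gamma)^\circ\bigr).
\end{equation}
The sum is over extensions of $t$ to $A_\sigma$. When $\gamma$ is trivial on
$s$ vertices, so that $t\in\cT^s$, we write $f_{\omega,t}$ for this function.

Suppose $\rho=\sigma\gamma\,\tau\,(\sigma'\gamma')^*$, with $\tau$ middle and the
other four ribbons left. Each boundary of $\tau$ is linked on both sides to
$R=U_\rho\cup V_\rho$. By Lemma~\ref{lem:prune} with $j=0$, no knot in
$\rho^\circ$ meets either boundary. Therefore
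\begin{equation}\label{eq:factor}
 w_\omega(\rho,R)=\sum_{t\text{ on }\gamma\tau\gamma'^*}\mu(t)\,
 F_{\gamma,t}(\sigma)\;\Gamma_t(\tau)\phi(\tau^\circ)\;F_{\gamma',t}(\sigma').
\end{equation}

A \emph{test vector} $u$ assigns a Euclidean vector $u_U$ to each clique of
size at most $r$, and zero to other sets. For a function $F$ of left ribbons
and an $s$-set $X\subseteq[n]$, put
\[
 F[X]=\sum_{\sigma:\ V_\sigma=X,\ |A_\sigma|\le m}
       p^{|A_\sigma|}F(\sigma)\,\xi_\sigma\,u_{U_\sigma}.
\]
A typing $t$ of the $s$ positions and a set $Y$ of positions define the
seminorm
\[
 \norm F_{t,Y}^2=p^s\sum_{|X|=s}\chi_t(X\setminus Y)\norm{F[X]}^2,\qquad
 \chi_t(S)=\prod_{\{x,y\}\subseteq S}\bigl(1+\Gamma(t_x,t_y)\xi_{xy}\bigr)\ge0 .
\]

\begin{definition}[Energy]
The \emph{energy} of $u$ in $\omega$ is
\[
 \cE_\omega(u)=\sum_{s\le r}\ \sum_{t\in\cT^s}\mu(t)
                  \norm{f_{\omega,t}}_{t,\varnothing}^2 .
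\]
Let $\cE_\ell(u)$ be its supremum over systems of level $\ell$, and let
$\cE_*(u)=\max_{\ell\le10r}n^{-\ell/10}\cE_\ell(u)$.
\end{definition}

The energy will be the main term of $\langle u,M_\omega u\rangle$. For the
moments \eqref{eq:pc}, the function $F_{\gamma,t}$ is a multiple of
$f_{\omega,t}$. The next theorem replaces that identity. It plays the role of
the intersection condition of Potechin and Rajendran \cite{PR}, with the
difference that the dominating term comes from other systems.

\begin{theorem}[Transfer]\label{thm:transfer}
Let $\omega$ have level $\ell\le9r$. Let $\gamma$ be a left ribbon with at
most $m$ vertices, and put $j=|U_\gamma|-|V_\gamma|$. There are
decompositions
$F_{\gamma,t}=\sum_{Y\subseteq U_\gamma\setminus V_\gamma}F^Y_{\gamma,t}$
with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $F^Y_{\gamma,t}=0$ unless $\gamma$ is thin. Adding to $\gamma$ an edge
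$xy$ inside $U_\gamma\setminus Y$, but not inside $V_\gamma$, multiplies
$F^Y_{\gamma,t}$ by $\Gamma(t_x,t_y)$.
\item For every test vector,
$\sum_t\mu(t)\norm{F^Y_{\gamma,t}}_{t,Y}^2\le n^{j/10}\cE_{\ell+j}(u)$.
\end{enumerate}
\end{theorem}

The proof, in Appendix~\ref{app:transfer}, selects terms by averaging over
complex phases. The cost of leaving the class of genuine systems is only
exponential in $m$.

\begin{lemma}[Complex systems]\label{lem:complex}
Let $\lambda\ge1$. In Definition~\ref{def:system}, allow $\mu$ and $\zeta$ to
be complex, and replace their constraints by
$\cT_0\ne\varnothing$, $\norm\mu_1\le\lambda$, and
$|\zeta(C)|\le\lambda2^{-3m}\theta^{\slk_\ell(C)}$. The resulting moments are
a linear combination of moments of level-$\ell$ systems, with coefficients of
total modulus $(2\lambda)^{O(m)}$. The resulting energy, with $|\mu(t)|$ in
its definition, is at most $(2\lambda)^{O(m)}\cE_\ell(u)$.
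\end{lemma}
\begin{proof}
Write $\mu=\sum_{k=0}^3\mathrm i^k\mu_k$ with $\mu_k\ge0$ of total mass at most
$2\lambda$, and $\zeta=\zeta_0+\mathrm i\zeta_1$ with $\zeta_0,\zeta_1$ real.
Let $\nu$ be the unit mass at one root type. The data
\[
 z\nu+\sum_{k=0}^3z_k\mu_k,\qquad z_4\zeta_0+z_5\zeta_1
\]
form a system when $z\in[1,3/2]$ and all $z_k\in[1/(8\lambda),1/(4\lambda)]$.
Its type weights are at least $|\mu|/(8\lambda)$. The moments and the
functions $f_{\omega,t}$ have degree at most $m$ in each of the seven
variables, and the complex system is a point whose coordinates have modulus
at most one. Lagrange interpolation from $m+1$ equally spaced points in each
interval has coefficients of total modulus $(2\lambda)^{O(m)}$. For the
energy, apply the triangle inequality; changing the weights on the $s\le m$
boundary positions costs at most $(8\lambda)^m$.
\end{proof}

\section{From transfer to positivity}\label{sec:positive}

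\begin{proposition}[Main term]\label{prop:main-term}
For every system of level $\ell\le9r$ and every test vector,
\[
 |\langle u,M_\omega u\rangle-\cE_\omega(u)|
 \le\tfrac1{100}\,n^{\ell/10}\cE_*(u).
\]
\end{proposition}

We group ribbons in $[n]$ into \emph{classes} under relabelings that preserve
the increasing order on each boundary. The matrix of a class has as its
$(U,V)$ entry the sum of $\xi_\rho$ over members with these boundaries. Up to
division by a number of automorphisms, it is a submatrix of a graph matrix.

\begin{lemma}[Size of the energy]\label{lem:apriori}
We have $\cE_\ell(u)\le8\norm u^2$ for all $\ell$, and
$\cE_*(u)\ge\frac14n^{-3r/5}\norm u^2$.
\end{lemma}
\begin{proof}
A thin left ribbon with $|A_\sigma|=a\ge1$ has $O(ra)$ edges and at most
$2a$ vertices outside $U_\sigma\cap V_\sigma$. There are $b^{O(ra)}$ such
classes. By Lemma~\ref{lem:norm}, each has norm at most $b^{O(ra)}n^{a/2}$.
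Hence the nontrivial ribbons contribute to $u\mapsto(f_{\omega,t}[X])_X$ an
operator of norm at most $\sum_{a\ge1}(b^{O(r)}p\sqrt n)^a\le1/2$, even when
all sizes of $X$ are taken together. Since $\chi_t(X)\le b^{rs}$, the energy
is at most $4\norm u^2\sum_s(2pb^r)^s\le8\norm u^2$.

For the lower bound, take one type of weight one, forbid the $0$-basic knots,
and let $\zeta$ vanish on all connected sets. The trivial ribbons contribute
$u_X$, and $\chi_t(X)\ge1$ on cliques. The energy is at least
$p^r\norm u^2/4$.
\end{proof}

\subsection{Chains and the intersection gain}

We use the recursion of \cite{BHKKMP} in a form that does not require the
coefficients to factor. A middle ribbon in $[n]$ is a \emph{chain} of length
zero. Let $\ch$ be a chain with boundaries $U,V$ and label set $W_\ch$. Let
$\gamma,\gamma'$ be left ribbons in $[n]$, not both trivial, with $V_\gamma=U$
and $V_{\gamma'}=V$. Suppose $U_\gamma$ is linked in $\gamma$ to
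$W_\gamma\cap(W_\ch\cup W_{\gamma'})$, and symmetrically for $\gamma'$.
Then $(\gamma,\ch,\gamma'^*)$ is a chain of length one greater, with boundaries
$U_\gamma,U_{\gamma'}$. The sum of the boundary sizes increases at each step,
so the length $|\ch|$ is at most $2r$.

Let $\xi_\ch$ be the product of the monomials of the pieces. Pieces may share
labels, but their composite $\hat\ch$ is formed from disjoint copies. For left
ribbons with $V_\sigma=U$ and $V_{\sigma'}=V$, put
$\rho=\sigma\hat\ch\sigma'^*$ and
\[
 J(\sigma,\ch,\sigma')=\one\{|W_\rho|\le m\}\,p^{|W_\rho|}\,
 w_\omega(\rho,U_\rho\cup V_\rho)\,\xi_\sigma\xi_\ch\xi_{\sigma'}\,
 \langle u_{U_\sigma},u_{U_{\sigma'}}\rangle .
\]

\begin{lemma}[Exact expansion]\label{lem:expansion}
$\langle u,M_\omega u\rangle
=\sum_\ch(-1)^{|\ch|}\sum_{\sigma,\sigma'}J(\sigma,\ch,\sigma')$.
\end{lemma}
\begin{proof}
Call a triple clean if $A_\sigma,W_\ch,A_{\sigma'}$ are pairwise disjoint.
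By Lemma~\ref{lem:cut}, the left side is the sum of $J$ over clean triples of
length zero. Given any triple, factor $\sigma=\sigma_1\gamma$ by that lemma
with $S=W_\sigma\cap(W_\ch\cup W_{\sigma'})$, and factor
$\sigma'=\sigma_1'\gamma'$ symmetrically. Both $\gamma$ and $\gamma'$ are trivial
exactly when the triple is clean. Otherwise
$(\sigma_1,(\gamma,\ch,\gamma'^*),\sigma_1')$ is a clean triple with the same
value of $J$. By uniqueness, this is a bijection from unclean triples of
length $l$ to clean triples of length $l+1$. The alternating sum telescopes.
\end{proof}

Classes of chains are defined by relabelings that preserve the order on the
two outer boundaries. Write $\hat\ch=\gamma\tau\gamma'^*$, where $\gamma$ and
$\gamma'$ now denote the composites of the pieces on each side. They are left
ribbons. Let $v$ be the number of vertices of $\hat\ch$, and let $T$ be the
intersection of its two boundaries. Put
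\[
 f=v-|T|,\qquad s=|U_\tau|,\qquad j=|U|-s,\qquad j'=|V|-s .
\]
The next lemma is a version of the intersection tradeoff in \cite{BHKKMP}.
We need the polynomial gain that it gives in $j+j'$.

\begin{lemma}[Intersection gain]\label{lem:gain}
If $v\le m$ and $\hat\ch$ has $e$ edges, the matrix of the class of $\ch$ has
norm at most $b^{O(e+rf)}n^{(v-s-j-j')/2}$.
\end{lemma}
\begin{proof}
A power $\xi_{xy}^k$ is an affine function of $\xi_{xy}$ with coefficients of
modulus at most $b^k$. Thus $\xi_\ch$ is a combination, with total coefficient
$b^{O(e)}$, of monomials $\xi_\alpha$, where $\alpha$ is a simple graph on
$W_\ch$ that contains every edge used exactly once.

Let $\alpha$ have $h$ isolated vertices outside $U\cup V$, and take a minimum
separator $S$. Split the other vertices into sets $W_0\supseteq U$ and
$W_{l+1}\supseteq V$ with intersection $S$, so that each edge of $\alpha$ lies
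in one of them. Apply Lemma~\ref{lem:sweep} to the $l$ pieces of the chain.
By the definition of a chain, we may take $z_i=s$ for $\tau$, and $z_i$ equal
to the size of the outer boundary for every other piece. The sum of the
$|W_i|$ is $v$ plus the sizes of the inner boundaries of those other pieces.
Hence
\[
 |W_\ch|+h-|S|\le v-s-j-j' .
\]
Lemma~\ref{lem:norm} completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main-term}}

\paragraph{Separating the truncations.}
In Lemma~\ref{lem:expansion}, replace the condition $|W_\rho|\le m$ by the
three conditions $|A_\sigma|,v,|A_{\sigma'}|\le m$. The added terms have
$m<|W_\rho|\le3m$, and only thin $\rho$ contribute. For $|W_\rho|=a$ there are
$b^{O(ra)}$ triples of classes. Each contributes at most
$(b^{O(r)}p\sqrt n)^a\norm u^2$, by multiplying the three norm bounds. For
$K_2$ large in terms of $\delta$,
\begin{equation}\label{eq:tail}
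 \sum_{a\ge m}(b^{O(r)}p\sqrt n)^a\le n^{-3r}.
\end{equation}
By Lemma~\ref{lem:apriori}, the change is at most $\cE_*(u)/200$.
By \eqref{eq:factor} and Theorem~\ref{thm:transfer}, the new sum is
\begin{equation}\label{eq:sum}
 \sum_{\ch:\,v\le m}(-1)^{|\ch|}p^v\xi_\ch\sum_{t\text{ on }\hat\ch}
 \mu(t)\Gamma_t(\tau)\phi(\tau^\circ)\sum_{Y,Y'}
 \bigl\langle F^Y_{\gamma,t}[U],F^{Y'}_{\gamma',t}[V]\bigr\rangle .
\end{equation}

\paragraph{Summing the boundary edges.}
Fix $Y,Y'$; both are disjoint from $T$. A pair of vertices of $\hat\ch$ inside
$U\setminus Y$, or inside $V\setminus Y'$, can be an edge of exactly one
piece, namely the innermost piece containing both. It lies in a boundary of
that piece, and in the outer boundary unless the piece is $\tau$. Adding or
removing this edge therefore preserves all the conditions defining a chain.
By Theorem~\ref{thm:transfer}(a), adding it multiplies the term by
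$\Gamma(t_x,t_y)\xi_{xy}$.

We may thus restrict \eqref{eq:sum} to chains with no such edges, and insert
the product of $1+\Gamma(t_x,t_y)\xi_{xy}$ over all these pairs. Share the
factor $\chi_t(T)$ equally between the two sides. The inserted product becomes
$\Delta(U)\Delta'(V)$, where
\[
 0\le\Delta(U)\le b^{rf}\chi_t(U\setminus Y)^{1/2},\qquad
 0\le\Delta'(V)\le b^{rf}\chi_t(V\setminus Y')^{1/2}.
\]
The chains with $f=0$ have length zero, and they contribute exactly
$\cE_\omega(u)$.

\paragraph{The remaining classes.}
A class with $f\ge1$ contributes only if $\gamma,\tau,\gamma'$ are thin.
It has no edge inside $T$, so it has $O(rf)$ edges. For fixed $Y,Y'$,
Lemma~\ref{lem:gain} bounds its contribution by
\[
 b^{O(rf)}(p\sqrt n)^{v-(|U|+|V|)/2}\,n^{-(j+j')/4}
 \sum_t\mu(t)\norm{F^Y_{\gamma,t}}_{t,Y}\norm{F^{Y'}_{\gamma',t}}_{t,Y'} .
\]
By Cauchy--Schwarz and Theorem~\ref{thm:transfer}(b), the last sum is at most
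\[
 2^fn^{(j+j')/20}\bigl(\cE_{\ell+j}(u)\,\cE_{\ell+j'}(u)\bigr)^{1/2}
 \le2^fn^{(j+j')/10}n^{\ell/10}\cE_*(u).
\]
Also $v-(|U|+|V|)/2\ge f/2$. The contribution is therefore at most
$b^{O(rf)}b^{-K_2rf/2}n^{\ell/10}\cE_*(u)$.

There are $b^{O(rf)}$ choices of the class and of $Y,Y'$. Indeed, each vertex
outside $T$ has $(3m)^{O(1)}$ choices for the interval of pieces containing
it, its boundary position, and the label it shares. It has $2^r$ choices of
neighbors in $T$. The edges outside $T$ form three thin graphs. For large
$K_2$, the sum over $f\ge1$ is at most $n^{\ell/10}\cE_*(u)/200$. \qed

\section{The mixture and the exact size constraint}\label{sec:size}

Put $\Sigma=\sum_ix_i$ and $k_0=pn/2$. Multiplication by $\Sigma$ replaces the
moments by
\[
 y^+_\omega(R)=|R|\,y_\omega(R)+\sum_{x\notin R}y_\omega(R\cup\{x\}).
\]
Let $M^+_\omega$ be the corresponding matrix on cliques of size at most $r$.

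\begin{lemma}[Concentration of the size]\label{lem:size}
For every system of level $\ell\le8r$,
\[
 \bigl|\langle u,(M^+_\omega-pn\mu(\cT_0)M_\omega)u\rangle\bigr|
 \le n^{1/4}n^{\ell/10}\cE_*(u).
\]
\end{lemma}
\begin{proof}
In $y_\omega(R\cup\{x\})$, distinguish whether $x$ is isolated. Adjoining an
isolated root to a graph on $W$, with $|W|<m$, multiplies its term in total by
$p(n-|W|)\mu(\cT_0)$. Allowing also $|W|=m$ changes the matrix by at most
$n^{1-3r}$ in norm, as in \eqref{eq:tail}. Apart from this negligible error,
$y^+_\omega-pn\mu(\cT_0)y_\omega$ is given by \eqref{eq:moments} with
$\phi(S)$, $S=W\setminus R$, replaced by
\[
 \sum_{x\in W}\one\{t_x\in\cT_0\}\,\phi(S\setminus\{x\})
 \;-\;p\mu(\cT_0)\,|W|\,\phi(S).
\]

For the first term, add a marked copy of each root type, with weight
multiplied by $z$. Let $\zeta$ vanish on sets containing a marked vertex.
Forbid the old forbidden sets that contain no marked vertex, and all
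$(\ell+1)$-basic knots. If $x$ is the only marked vertex, the new value of
$\phi(S)$ is the old value of $\phi(S\setminus\{x\})$, by
Lemma~\ref{lem:exist}(b). Thus the first term is the coefficient of $z$.
Likewise, $|W|\phi(S)$ is the coefficient of $z$ when $\mu$ is replaced by
$(1+z)\mu$.

Extract both coefficients by averaging over $|z|=1$.
Lemma~\ref{lem:complex} and Proposition~\ref{prop:main-term} bound the result
by $2^{O(m)}n^{(\ell+1)/10}\cE_*(u)$, which suffices for small $\delta$.
\end{proof}

\begin{proposition}[A positive mixture]\label{prop:mixture}
There is a linear functional $\cL$ on polynomials of degree at most $2r+1$
that respects the Boolean and nonedge constraints and satisfies
\[
 \cL(1)>0,\qquad \cL(F^2)\ge0,\qquad \cL\bigl((\Sigma-k_0)F^2\bigr)\ge0
 \qquad(\deg F\le r).
\]
\end{proposition}
\begin{proof}
It suffices to find a convex combination of the pairs
$(M_\omega,M^+_\omega-k_0M_\omega)$ in which both matrices are positive
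definite. If there is none, convex separation gives test vectors $u_0,u_1$,
not both zero, such that for all systems
\begin{equation}\label{eq:separate}
 \langle u_0,M_\omega u_0\rangle
 +k_0^{-1}\langle u_1,(M^+_\omega-k_0M_\omega)u_1\rangle\le0 .
\end{equation}
Let $u=u_0\oplus u_1$, so that $\cE_\omega(u)=\cE_\omega(u_0)+\cE_\omega(u_1)$.
Choose a level $\ell$ and a system of that level with
$\cE_\omega(u)\ge\frac12n^{\ell/10}\cE_*(u)$. Lemma~\ref{lem:apriori} gives
$n^{\ell/10}\le64n^{3r/5}$, so $\ell\le7r$. Since
$(pn\mu(\cT_0)-k_0)/k_0\in[1,3]$, Proposition~\ref{prop:main-term} and
Lemma~\ref{lem:size} bound the left side of \eqref{eq:separate} from below by
\[
 \cE_\omega(u)-\Bigl(\frac4{100}+\frac{n^{1/4}}{k_0}\Bigr)n^{\ell/10}\cE_*(u).
\]
This is positive because $k_0\ge n^{2/5}/2$, a contradiction.
\end{proof}

It remains to pass from an inequality to an equation. As in \cite{MPW,Pang},
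we derive the lower moments from those of top degree. The formula below
describes a random $k$-subset of a larger clique. We write $(a)_i$ for the
falling factorial and $x_R=\prod_{i\in R}x_i$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r=\max\{d,\lceil\log_b\log n\rceil\}$, so that $b^r\le b^d\log n$.
For $K$ large, the hypothesis on $k$ implies \eqref{eq:r} and
$k_0\ge2k\ge k+d$. With $\cL$ from Proposition~\ref{prop:mixture}, define
\[
 \cL_k(x_R)=(k)_{|R|}\,\cL\bigl(x_R\,(\Sigma-|R|)_{d-|R|}\bigr)
 \qquad(|R|\le d),
\]
and extend by Boolean reduction. These moments vanish on noncliques. For
$|R|<d$, the identity $\sum_{i\notin R}x_Rx_i=(\Sigma-|R|)x_R$ gives
$\sum_{i\notin R}\cL_k(x_Rx_i)=(k-|R|)\cL_k(x_R)$, which is the size
constraint.

Both $(\Sigma)_d$ and $(\Sigma-k)_i$, for $i\le d$, are polynomials in
$\Sigma-k_0$ with positive coefficients. In particular $\cL_k(1)>0$.
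The size constraint lets us replace $x_U$ by
$\sum_{i\notin U}x_Ux_i/(k-|U|)$ when $|U|<d/2$. So positivity need only be
checked for $F=\sum_{|U|=d/2}c_Ux_U$. Vandermonde's identity gives
\[
 (k)_{d-j}(\Sigma-d+j)_j=\sum_{i=0}^j\binom ji(k)_{d-i}(\Sigma-k)_i .
\]
Applying it with $j=|U\cap V|$ to each product $x_Ux_V$, we find
\[
 \cL_k(F^2)=\sum_{|I|\le d/2}(k)_{d-|I|}\,
 \cL\Bigl((\Sigma-k)_{|I|}\Bigl(\sum_{U\supseteq I}c_Ux_U\Bigr)^2\Bigr)\ge0 .
\]
The functional $\cL_k/\cL_k(1)$ has all the required properties. Only the
event of Lemma~\ref{lem:norm} was used, so the conclusion holds for all
$d$ and $k$ at once.
\end{proof}

\section{Concluding remarks}

The quadratic dependence on $\eps$ in earlier bounds comes from dense shapes
that a degree-$d$ certificate does not need. Removing them breaks the exact
factorization of the coefficients, but only near a small number of knots.
Allowing a mixture of constructions absorbs this local failure.

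Two quantitative questions remain. The first is whether the fixed power of
$\log n$ can be removed uniformly in $d$. Separator-selected fluctuations make
some logarithms unavoidable for individual graph matrices \cite{XFQT}, so
sharper estimates shape by shape will not suffice. The second is the best
constant in the exponent of $q^d$. Our argument determines its order but
makes no attempt to optimize $K$.

\appendix
\section{Complete proof of the transfer theorem}\label{app:transfer}

If $j=0$, then $\gamma$ is trivial and there is nothing to prove. Assume
$j\ge1$. Write $X=U_\gamma$ and $B=W_\gamma\setminus X$. For a left ribbon
$\sigma$, put $H=\sigma\gamma$ and $A=A_\sigma$. The separation $(A,X,B)$
satisfies the hypotheses of Lemma~\ref{lem:prune} with $R=U_\sigma\cup V_\gamma$.

\subsection{Isolating the knots that are cut}

Let $\hat\zeta$ and $\hat\kappa$ be the M\"obius transforms of $\phi$ and
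$\kappa$, so that $\phi(S)=\sum_{D\subseteq S}\hat\zeta(D)$. The function
$\hat\zeta$ is local and multiplicative over components, and
\[
 \hat\zeta(D)=\sum_{D_1\cup D_2=D}\hat\kappa(D_1)\zeta(D_2).
\]
We have $|\hat\kappa|\le2^{3m}$. Expanding $\kappa(S)$ as the product of
$1-\one\{C\subseteq S\}$ over forbidden $C$ shows that $\hat\kappa$ is
supported on unions of forbidden sets. Those sets have slack zero. Repeated
use of Lemma~\ref{lem:union} therefore gives, for connected $C$,
\begin{equation}\label{eq:zetahat}
 |\hat\zeta(C)|\le6^{3m}\theta^{\slk_\ell(C)} .
\end{equation}

In the expansion of $\phi(H^\circ)$, sum out the components that avoid $X$.
Then multiply by $\kappa(\sigma^\circ)\kappa(\gamma^\circ)$, which does not
change $\phi(H^\circ)$. The result is
\begin{equation}\label{eq:split}
 \phi(H^\circ)=\kappa(\sigma^\circ)\kappa(\gamma^\circ)\sum_D\hat\zeta(D)\,
 Z(\sigma^\circ\setminus N[D])\,Z(\gamma^\circ\setminus N[D]),
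\end{equation}
where $D$ ranges over the subsets of $H^\circ$ all of whose components meet
$X$. Define $F^Y_{\gamma,t}$ by inserting in \eqref{eq:F} the terms with
$D\cap X=Y$. Part (a) follows from the factor $\kappa(\gamma^\circ)$ and from
locality. We have
$F^\varnothing_{\gamma,t}=\Gamma_t(\gamma)\phi(\gamma^\circ)f_{\omega,t|_X}$,
so for $Y=\varnothing$ the sum in (b) is at most $2^{m+2}\cE_\omega(u)$.
Assume from now on that $Y\ne\varnothing$ and that $\gamma$ is thin.

\subsection{Cores and patterns}

Only thin $\sigma$ contribute, and only sets $D$ whose components
$C_1,\dots,C_c$ have finite $\slk_\ell$. Order the components by their first
vertex in $X$. Lemma~\ref{lem:prune} gives $c\le\sum_ij_i\le j$. Call any
$C_i'\subseteq C_i\cap A$ satisfying \eqref{eq:core} a \emph{core} of $C_i$.
Cores exist, and they are determined by $H_{C_i}$, $C_i\cap A$, and $j_i$.
Let $\tilde\zeta(C_i)$ be $\hat\zeta(C_i)$ divided by the number of cores.
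Then $\hat\zeta(D)$ is the sum of $\prod_i\tilde\zeta(C_i)$ over all choices
of cores. For one choice, put
\[
 P_i=C_i\setminus C_i',\qquad P=\bigcup_iP_i,\qquad \pi=|P|,\qquad
 Q=P\cup\bigcup_i\bigl(N(C_i)\setminus N(C_i')\bigr).
\]
Since $\partial C_i'\ge\partial C_i$, we have
$|N(C_i)\setminus N(C_i')|\le|N(C_i')\setminus N(C_i)|\le|P_i|$. Thus
$|Q|\le2\pi$. Also
\[
 P\cap X=Y,\qquad N[D]=Q\cup\bigcup_iN[C_i'],\qquad N[D]\cap B=Q\cap B .
\]

A \emph{configuration} on $\sigma$ consists of $D$, a choice of cores, and a
numbering of $Q\cap A$ by $[a]$, where $a=|Q\cap A|$. It identifies $Q$ with
the set of \emph{names} $(Q\cap W_\gamma)\sqcup[a]$. Its \emph{pattern} records:
\begin{itemize}
\item the set of names, with the subsets $P_i$ and $Q\cap N(C_i')$;
\item the edges of $H$ between $P$ and $Q\cup X$;
\item the sizes $|C_i'|$, and the number $e_i$ of edges from $P_i$ to
$N(C_i)\setminus Q$.
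\end{itemize}
The pattern determines each $j_i$. Since $N(C_i)\setminus Q\subseteq N(C_i')$,
we have $e_i\le g|P_i|$. For given $\pi$, only $b^{O(r\pi)}$ patterns occur.
This uses $c\le\min\{r,\pi\}$, $3m\le b^r$, and the fact that the recorded
edges inside $Q$ form two thin graphs.

\subsection{A system that recognizes one pattern}

Fix a pattern that occurs, and fix a type in $\cT$ for every name. For
$z\in[0,1/2]$ we define new data $\omega'$. Each new type has an underlying
old type.

\paragraph{Types.}
The new types are the names, and the pairs $(t_0,o)$ of an old type $t_0$ and
a \emph{mark} $o$. A mark is either a star or a subset of $P$. The weights are
\[
 \mu'(\text{name})=\frac1{|Q|},\qquad \mu'(t_0,\star)=\mu(t_0),\qquad
 \mu'(t_0,o)=\mu(t_0)\prod_{i:\ o\cap P_i\ne\varnothing}2^{-|P_i|}.
\]
Their sum is at most $2^{c+3}$. A new type is a root type if its old type is
one and it is not a name in $P$.

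A typed configuration has a \emph{canonical} new typing. The vertices of $Q$
receive their names, the cores receive stars, and every other vertex $x$ of
$\sigma$ receives the mark $N_H(x)\cap P$. The restriction $t'$ of this typing
to $X$ depends only on the pattern and on $t$.

\paragraph{Edges.}
Pairs that involve no name in $P$ keep their old weight. So do pairs
consisting of such a name and a star. Any other pair involving a name in $P$
is \emph{announced} if the pattern joins the two names, or if the other type
has a mark containing that name. An announced pair has $z$ times its old
weight, and the remaining pairs have weight zero.

\paragraph{Knots.}
Keep the forbidden sets, read through the old types. Define a local function
$\psi_i$ of connected sets $C'$ as follows. It vanishes unless three conditions
hold:
\begin{itemize}
\item $C'$ has the recorded size $|C_i'|$ and consists of starred vertices;
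\item the names on $N(C')$ are those recorded for $N(C_i')$, each used once;
\item the other vertices of $N(C')$ carry marks $o\subseteq P$, and the sum of
$|o\cap P_i|$ over them is $e_i$.
\end{itemize}
In that case, add a vertex for each missing name that lies in $P_i$ or is
joined to it in the pattern. Then add all announced edges at $P_i$. This
rebuilds the typed local graph of a set $C_i=C'\cup P_i$. If the rebuilt graph
has at most $3m$ vertices, $C_i$ has finite $\slk_\ell$, and $C'$ is a core of
$C_i$, put
\[
 \psi_i(C')=2^{|P_i|d_i}\,\tilde\zeta(C_i),
\]
where $d_i\le g$ counts the vertices of $N(C')$ whose mark meets $P_i$.
Otherwise put $\psi_i(C')=0$. By \eqref{eq:core} and \eqref{eq:zetahat},
\[
 |\psi_i(C')|\le\lambda_i2^{-3m}\theta^{\slk_{\ell+j}(C')},\qquad
 \lambda_i=12^{3m}\,2^{g|P_i|}\,\theta^{\eta|P_i|-j_i}.
\]
Set
\[
 \zeta'(C)=\zeta(C)\one\{C\text{ contains no name and no star}\}
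           +\sum_i\psi_i(C)/\lambda_i .
\]
These data satisfy Lemma~\ref{lem:complex} at level $\ell+j$, with
$\lambda=2^{c+3}$.

\subsection{Extracting the pattern}

Introduce independent uniform complex phases. One multiplies the weight of
each name, one multiplies all starred weights, and one multiplies each
$\psi_i$. A last phase multiplies the weight of $(t_0,o)$, for $o\subseteq P$,
through its $|o|$-th power. Expand $f_{\omega',t'}(\sigma)$ as a sum over
typings of $A$ and subsets of $\sigma^\circ$. A single Fourier coefficient in
the phases retains exactly the terms in which:
\begin{enumerate}[label=(\arabic*)]
\item each name in $[a]$ occurs once on $A$, and no other name occurs there;
\item each $\psi_i$ is used on exactly one component, which we call $C_i'$;
\item the number of stars is the sum of the recorded core sizes;
\item the marks $o\subseteq P$ on $A\cup X$ have total size $\sum_ie_i$.
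\end{enumerate}
By (2) and (3), all stars lie in the sets $C_i'$. By (2) and (4), every vertex
whose mark meets $P_i$ lies in $N(C_i')$.

Let $e$ be the total size of the marks on $A$, plus the number of recorded
edges meeting $[a]$. This number is fixed by the pattern, and $e=O(r\pi)$.
Each retained term uses at most $e$ announced edges, so the Fourier
coefficient is a polynomial in $z$ of degree at most $e$. Let $\Psi(\sigma)$ be
its coefficient of $z^e$. This keeps the terms in which all $e$ edges are
present in $\sigma$.

In a nonzero term of $\Psi$, the edges of $H$ at $P_i$ are now precisely the
announced ones and edges to $C_i'$. There are none to another core, because no
name in $P_i$ is recorded on its boundary. Hence the sets $C_i=C_i'\cup P_i$
are pairwise nontouching, and their local graphs in $H$ are the ones rebuilt
by $\psi_i$. They lie in $H^\circ$, since names in $P$ are not root types and
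the pattern places none in $V_\gamma$. The term is therefore a configuration
with the given pattern, carrying its canonical typing. Conversely, the
canonical typing of every such configuration satisfies (1)--(4) and uses all
$e$ edges.

The factors $2^{|P_i|d_i}$ cancel the discounts on the marks in $A$, and leave
a factor $\varrho\ge1$ from the marks in $X$ that depends only on the pattern.
The remaining components range over subsets of $\sigma^\circ$ that avoid $Q$
and every $N[C_i']$. They sum to $Z(\sigma^\circ\setminus N[D])$. Comparison
with \eqref{eq:split} gives the exact identity
\begin{equation}\label{eq:identity}
 F^Y_{\gamma,t}=\Gamma_t(\gamma)\kappa(\gamma^\circ)
 \sum_{\text{patterns}}Z(\gamma^\circ\setminus Q)\,
 \frac{\prod_i\lambda_i}{\varrho\,a!}
 \sum_{t|_{[a]}}\mu(t|_{[a]})\,\Psi .
\end{equation}
Here names in $W_\gamma$ take their types from $t$, the inner sum assigns types
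to the other names, and $a!$ accounts for their numberings.

\subsection{The cost}

Interpolation at $e+1$ equally spaced points of $[0,1/2]$ writes $\Psi$ as a
combination of phase averages of functions $f_{\omega',t'}$, with coefficients
of total modulus $2^{O(r\pi)}$. The data $\omega'$ do not depend on the types
of $X\setminus Q$, and distinct choices of these types give distinct $t'$.
Moreover,
\[
 \mu(t|_{X\setminus Q})\le b^{O(r\pi)}|\mu'(t')|,\qquad
 \chi_t(X\setminus Y)\le2^{r\pi}\chi_{t'}(X),
\]
where the last factor uses the new edge weights. The second inequality holds
because $t'$ has no stars, so every pair in $X$ that meets $Y$ has weight at
most $1/2$. Lemma~\ref{lem:complex} now gives
\[
 \sum_{t|_{X\setminus Q}}\mu(t|_{X\setminus Q})\norm\Psi_{t,Y}^2
 \le b^{O(r\pi+jm)}\cE_{\ell+j}(u).
\]
The types of $Q\cup B$ have total weight $2^{O(m)}$, and
$\prod_i\lambda_i\le b^{O(r\pi+jm)}\theta^{\eta\pi-j}$. Apply Minkowski's
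inequality to \eqref{eq:identity}, using $\theta^\eta=b^{-K_1r}$:
\[
 \Bigl(\sum_t\mu(t)\norm{F^Y_{\gamma,t}}_{t,Y}^2\Bigr)^{1/2}
 \le b^{(3K_1+O(1))jm}\,\cE_{\ell+j}(u)^{1/2}
     \sum_{\pi\ge1}b^{(O(1)-K_1)r\pi}.
\]
Choose $K_1$ so that the last sum is at most one. Then choose $\delta$ so that
the first factor is at most $n^{j/20}$, which is possible since
$b^m\le n^\delta$. This proves Theorem~\ref{thm:transfer}. \qed

\section{The matching upper bound}\label{app:upper}

We prove Proposition~\ref{prop:upper}. For a $t$-set $S$, let $N_S$ be its
common neighborhood in $G$. Let $B_S$ be the matrix on $N_S$ with zero diagonal
and off-diagonal entries $\one\{ij\in G\}-q$. Given $N_S$, the entries above
the diagonal are independent, centered, and bounded. Chernoff's bound, and
Hoeffding's inequality on a net of the sphere, give
\[
 |N_S|\le2nq^t+O(\log^2n),\qquad \norm{B_S}=O\bigl(\sqrt{|N_S|}+\log n\bigr),
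\]
except with probability $n^{-2\log n}$. A union bound covers all $S$ with
$t\le\log n$.

Suppose $\cL$ is feasible at degree $2t+2$, with $k>t+1$. The size constraint
gives $\sum_{|S|=t}\cL(x_S)=\binom kt>0$, so $\cL(x_S)>0$ for some $S$.
The matrix $\Lambda=(\cL(x_Sx_ix_j)/\cL(x_S))_{i,j\in N_S}$ is positive
semidefinite and vanishes on nonedges. Its trace is $k-t$, and its off-diagonal
entries sum to $(k-t)(k-t-1)$. Hence
\[
 (1-q)(k-t)(k-t-1)=\langle B_S,\Lambda\rangle\le(k-t)\norm{B_S},
\]
and $k\le t+1+2\norm{B_S}=O(\sqrt{nq^t}+\log n)$. \qed

\begin{thebibliography}{99}
\bibitem{AMP} K.~Ahn, D.~Medarametla, and A.~Potechin.
Graph matrices: norm bounds and applications. arXiv:1604.03423.
\bibitem{AKS} N.~Alon, M.~Krivelevich, and B.~Sudakov.
Finding a large hidden clique in a random graph.
\emph{Random Structures \& Algorithms} 13, 1998.
\bibitem{BHKKMP} B.~Barak, S.~B. Hopkins, J.~Kelner, P.~K. Kothari, A.~Moitra,
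and A.~Potechin. A nearly tight sum-of-squares lower bound for the planted
clique problem. \emph{SIAM J. Comput.} 48, 2019. arXiv:1604.03084.
\bibitem{FK} U.~Feige and R.~Krauthgamer.
The probable value of the Lov\'asz--Schrijver relaxations for maximum
independent set. \emph{SIAM J. Comput.} 32, 2003.
\bibitem{HKPRS} S.~B. Hopkins, P.~Kothari, A.~Potechin, P.~Raghavendra, and
T.~Schramm. On the integrality gap of degree-4 sum of squares for planted
clique. \emph{ACM Trans. Algorithms} 14, 2018.
\bibitem{JPRTX} C.~Jones, A.~Potechin, G.~Rajendran, M.~Tulsiani, and J.~Xu.
Sum-of-squares lower bounds for sparse independent set. FOCS 2021.
arXiv:2111.09250.
\bibitem{KM} D.~Kunisky and S.~Mao.
Improved polynomial-time algorithms for detecting and recovering planted
$\Theta(\sqrt n)$-cliques. arXiv:2609.24780.
\bibitem{MPW} R.~Meka, A.~Potechin, and A.~Wigderson.
Sum-of-squares lower bounds for planted clique. STOC 2015. arXiv:1503.06447.
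\bibitem{Pang} S.~Pang. SOS lower bound for exact planted clique.
CCC 2021, LIPIcs 200, 26:1--26:63.
\bibitem{PR} A.~Potechin and G.~Rajendran.
Machinery for proving sum-of-squares lower bounds on certification problems.
arXiv:2011.04253.
\bibitem{PX} A.~Potechin and J.~Xu.
Sharp Lov\'asz-theta bounds on random graphs. arXiv:2609.30064.
\bibitem{RS} D.~E. Roberson and T.~Seppelt.
Lasserre hierarchy for graph isomorphism and homomorphism
indistinguishability. ICALP 2023.
\bibitem{SW} T.~Saranurak and D.~Wang.
Expander decomposition and pruning: faster, stronger, and simpler.
SODA 2019. arXiv:1812.08958.
\bibitem{ST} P.~D. Seymour and R.~Thomas.
Graph searching and a min-max theorem for tree-width.
\emph{J. Combin. Theory Ser. B} 58, 1993.
\bibitem{XFQT} H.~Xu, S.~Fu, Y.~Qiao, and D.~Tao.
Sharp norms from finite structure: graph matrices and structured chaoses.
arXiv:2609.14266.
\end{thebibliography}
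\end{document}
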